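\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{thm}{Theorem}[section]
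\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{warning}[thm]{Warning}

\title{Morphisms from a Fixed Variety to General Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be any complex projective variety of dimension $k$. We determine when $Y$ has a generically finite morphism to a very general complete intersection $X\subset\PP^n$: for $n\geq 6k(k+1)(k+3)$ and arbitrary multidegree, this happens if and only if $X$ contains a $k$-plane. More generally, for every $n$ we bound the number of moduli of a variety mapping to $X$ from below in terms of the expected dimension of the Fano scheme of $k$-planes. The bounds do not depend on the degree of the morphism. As an application, for large $n$ we find the exact degree, roughly $\sqrt{6n}$, beyond which a given family of rational surfaces no longer maps to a very general hypersurface. Such non-existence results were previously known for degrees close to $n$.
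\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d$. Clemens proved that $X$ has no rational curves if $d\geq 2n-1$ \cite{clemens}, and Voisin lowered the bound to $2n-2$ for $n\geq 4$ \cite{voisin}. Since $X$ contains lines when $d\leq 2n-3$, her theorem says that $\PP^1$ maps non-trivially to $X$ only if it does so linearly. The rational curves in somewhat smaller degrees were classified in \cite{pacienza,ry,coskun}, and there are analogous results for complete intersections \cite{ein,bp}. All of this work concerns varieties $X$ of general type.

It is natural to ask the same question with $\PP^1$ replaced by $\PP^k$, or by some other fixed variety $Y$ of dimension $k$. If $X$ contains a $k$-plane, then $Y$ has a finite morphism to $X$ by Noether normalization. The problem is whether there can be such a morphism when $X$ has no $k$-plane. For $k\geq 2$, the $k$-planes already disappear when $d$ is of order $n^{1/k}$, so the critical hypersurfaces are Fano of very large index. Existence results for non-linear maps from $\PP^k$ can be found in \cite{starr,mishra}.

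Non-existence results in the Fano range have concentrated on rational surfaces, since these are relevant to the question of unirationality. Beheshti and Starr showed that a general Fano hypersurface of index one is not covered by images of del Pezzo surfaces \cite{bs}. Surfaces ruled by lines, or by rational curves of small degree, are treated in \cite{ry,br1}. The closest result to ours is due to Beheshti and Riedl \cite{br2}. Given a family of rational surfaces, they prove that no member has a generically finite morphism to $X$ when $n$ is large and $d$ is sufficiently close to $n$. This leaves open the degrees between that range and $\sqrt{6n}$, where planes appear.

\subsection{Summary of Results}
In this article, we close this gap, and we do so for source varieties of every dimension and for all complete intersections. Let $X\subset\PP^n$ be a very general complete intersection of multidegree $(d_1,\ldots,d_c)$, with all $d_i\geq 2$. The expected dimension of its Fano scheme of $k$-planes is
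\[
\delta=(k+1)(n-k)-\sum_{i=1}^c\binom{d_i+k}{k}.
\]
Consider a projective variety $Y$ of dimension $k\geq 1$ and a morphism $\varphi:Y\to X$ which is generically finite onto its image. Suppose that $Y$ depends on at most $\mu$ moduli, see Definition \ref{defn:moduli}. For instance, we may take $\mu=0$ if $Y$ is defined over $\overline\QQ$, or if $Y$ is chosen before $X$. We prove that
\begin{equation}\label{eqn:first}
\mu\geq-\delta-k(k+2),
\end{equation}
see Theorem \ref{thm:first}. Our main result, Theorem \ref{thm:main}, is that either $\varphi(Y)$ is a $k$-plane or
\begin{equation}\label{eqn:second}
\mu>-\delta+\frac{n}{6(k+1)}-(k^2+3k+1).
\end{equation}
Nothing is assumed about the singularities or the canonical class of $Y$, or about the degree of $\varphi$.

These inequalities have the following consequences.
\begin{itemize}
\item If $n\geq 6k(k+1)(k+3)$, a fixed variety $Y$ has a generically finite morphism to $X$ if and only if $X$ contains a $k$-plane (Corollary \ref{cor:exist}). In particular, this determines when there is a non-constant morphism $\PP^k\to X$.
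\item For hypersurfaces of degree $d\geq 5$, the same is true for every $n$, apart from finitely many pairs $(d,k)$ (Corollary \ref{cor:hyp}).
\item If $\delta\geq 0$ is small compared with $n$, the $k$-planes are the only $k$-dimensional images of $Y$ in $X$ (Corollary \ref{cor:only}).
\item If $X$ is a hypersurface and $n\geq 36(\rho+3)$, a smooth rational surface of Picard number $\rho\geq 2$ has a generically finite morphism to $X$ if and only if $(d+1)(d+2)\leq 6(n-2)$ (Corollary \ref{cor:surfaces}).
\end{itemize}
Some lower bound on $n$ is necessary, but we do not claim that ours is optimal. Our results are about morphisms rather than rational maps, and they do not decide whether $X$ is unirational. We discuss both points in \S\ref{sec:limits}.

\begin{ex}[See Examples \ref{ex:1}, \ref{ex:2}, and \ref{ex:3}]
Let $X$ be a very general hypersurface of degree $34$ in $\PP^n$. For $n=212$, it contains finitely many planes, and any other surface in $X$ is not the image of a projective surface defined over $\overline\QQ$. For $n\leq 211$, every morphism $\PP^2\to X$ is constant, although for $n=211$ the variety $X$ is Fano of index $178$. For $n=34$, a smooth rational surface with a generically finite morphism to $X$ has Picard number at least $265$.
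\end{ex}

\subsection{Organization and Methods}
In \S\ref{sec:prelim} we place $\varphi$ in a family and differentiate. If $Y$ is a $k$-plane, the condition $\delta\geq0$ expresses that the normal bundle of $Y$ has enough sections to follow every deformation of $X$. For arbitrary $Y$ we have no control over the number of such sections. In \S\ref{sec:count} we get around this by reducing to positive characteristic and twisting by sheaves whose cohomology is asymptotically that of a trivial bundle on $\PP^k$. These are the lim Ulrich sequences of Ma \cite{ma} and Iyengar, Ma, and Walker \cite{imw}. We obtain \eqref{eqn:first}, along with a constraint at each point of $Y$. The latter comes from adding variables to the equations of $X$, an infinitesimal version of a device of Riedl and Yang \cite{ry}.

In \S\ref{sec:main} we use this constraint to attach a linear space to the general point of $\varphi(Y)$, and show that it equals $\varphi(Y)$. The idea of extracting a line from multiplication maps, and of controlling its variation by a bracket computation, is due to Voisin, Clemens, and Ran \cite{voisin,clemens2,cr}. We need a version for linear spaces of any dimension which tolerates errors of small rank. The applications are collected in \S\ref{sec:apps}.

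\section{Preliminaries}\label{sec:prelim}
\subsection{Linear Subspaces and Expected Dimension}
Except in \S\ref{sec:frob} and \S\ref{sec:sections}, the ground field is $\CC$. Varieties are reduced and irreducible. A morphism is called \emph{generically finite} if it is generically finite onto its image.

We view $\PP^n$ as the space of lines in $W=\CC^{n+1}$, and write $V=W^*$. Fix $k\geq 1$ and degrees $d_1,\ldots,d_c\geq 2$, and set
\[
S=\bigoplus_{i=1}^c\Sym^{d_i}V,\qquad S'=\bigoplus_{i=1}^c\Sym^{d_i-1}V.
\]
Each $F\in S$ cuts out a subscheme $X_F\subset\PP^n$. For a linear space $\Lambda\subset\PP^n$, let $I_\Lambda\subset S$ consist of the tuples vanishing on $\Lambda$. It is spanned by the products $lG$, where $l\in V$ vanishes on $\Lambda$ and $G\in S'$. If $\dim\Lambda=r$, its codimension is
\[
D_r=\sum_{i=1}^c\binom{d_i+r}{r}.
\]
We write $\delta_r=(r+1)(n-r)-D_r$, and abbreviate $D=D_k$ and $\delta=\delta_k$.

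\begin{thm}[{\cite[Theorem 2.1]{dm}}]\label{thm:dm}
If $\delta<0$, then $X_F$ contains no $k$-plane for general $F$. If $\delta\geq 0$ and $n\geq 2k+c$, then for general $F$ the Fano scheme of $k$-planes in $X_F$ is non-empty of dimension $\delta$.
\end{thm}

The condition $n\geq 2k+c$ follows from $\delta\geq 0$ as soon as $n\geq 4k$. Indeed, $D\geq 3c(k+1)/2$, so $\delta\geq 0$ gives $c\leq 2(n-k)/3\leq n-2k$.

\begin{ex}[Degree $34$]\label{ex:1}
Take $c=1$, $d_1=34$, and $k=2$. Then $D=630$ and $\delta=3(n-212)$. A general hypersurface of this degree contains planes exactly when $n\geq 212$, and finitely many when $n=212$.
\end{ex}

\subsection{Families of Morphisms}
We next make the terms ``very general'' and ``number of moduli'' precise. Fix a countable subfield $\kk\subset\CC$.

\begin{defn}\label{defn:moduli}
The complete intersection $X_F$ is \emph{$\kk$-generic} if the coefficients of $F$ are algebraically independent over $\kk$. The \emph{number of moduli} $\mu_\kk(Y)$ of a complex projective variety $Y$ is the least transcendence degree over $\kk$ of a field $\kk\subset\kk'\subset\CC$ over which $Y$ can be defined as an abstract variety.
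\end{defn}

The $\kk$-generic tuples $F$ form the complement of countably many hypersurfaces in $S$. Any given $Y$ has $\mu_\kk(Y)=0$ for a suitable $\kk$. Likewise, given a family of projective varieties over a base of dimension $\mu$, we may choose $\kk$ so that all of its members satisfy $\mu_\kk(Y)\leq\mu$.

From now on, $Y$ is a projective variety of dimension $k$.

\begin{defn}
A \emph{family of morphisms} from $Y$ consists of a smooth variety $B$ and morphisms $F:B\to S$ and $\varphi:Y\times B\to\PP^n$, such that for each $b\in B$ the map $\varphi_b:Y\to\PP^n$ is generically finite with image in $X_{F(b)}$. Its \emph{codimension} is the codimension in $S$ of the closure of $\GL(W)\cdot F(B)$. The family is \emph{non-linear} if some $\varphi_b(Y)$ is not a $k$-plane.
\end{defn}

Replacing $B$ by a dense open subset does not change the codimension. It also preserves non-linearity, since it is an open condition on $b$ that $k+2$ given points of $Y$ have linearly independent images.

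\begin{lemma}\label{lemma:spread}
Every generically finite morphism from $Y$ to a $\kk$-generic complete intersection belongs to a family of codimension at most $\mu_\kk(Y)$.
\end{lemma}
\begin{proof}
Choose an algebraically closed field $\kk'\subset\CC$ of transcendence degree $\mu_\kk(Y)$ over $\kk$, and a model of $Y$ over $\kk'$. The morphism and the equations of the complete intersection are defined over a finitely generated $\kk'$-algebra $R\subset\CC$. After localizing $R$, we may assume that $\spec R$ is smooth and that all the morphisms it parametrizes are generically finite. The coefficients of the equations generate a field of transcendence degree at least $\dim S-\mu_\kk(Y)$ over $\kk'$, and this transcendence degree is the dimension of the image of $\spec R$ in $S$. We take $B=\spec(R\otimes_{\kk'}\CC)$.
\end{proof}

\subsection{Tangent Maps}\label{sec:tangent}
Fix a family of morphisms from $Y$ of codimension $\mu$. For $b\in B$, set $L=\varphi_b^*\CO(1)$ and
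\[
E^\circ=T_bB\oplus\mathfrak{gl}(W).
\]
Differentiating $F(b)\circ g^{-1}$ and $g\circ\varphi_b$ with respect to $(b,g)\in B\times\GL(W)$ at $g=1$ gives linear maps
\[
f:E^\circ\to S,\qquad v:E^\circ\to H^0(Y,\varphi_b^*T_{\PP^n}).
\]
Since $F(b)$ vanishes on $\varphi_b(Y)$, its Jacobian matrix induces a map of vector bundles $dF:\varphi_b^*T_{\PP^n}\to\bigoplus_iL^{d_i}$. By the chain rule,
\begin{equation}\label{eqn:chain}
dF(v(t))+\varphi_b^*f(t)=0\qquad\text{for all } t\in E^\circ.
\end{equation}

By generic smoothness and $\GL(W)$-equivariance, $f(E^\circ)$ has codimension $\mu$ for general $b$. After shrinking $B$, we may fix a subspace $\Sigma\subset S$ of dimension $\mu$ which is complementary to $f(E^\circ)$ for all $b$. We put $E=E^\circ\oplus\Sigma$, and extend $f$ by the inclusion of $\Sigma$ to a \emph{surjection} $f:E\to S$.

Now let $y\in Y$ and $x=\varphi_b(y)$. Let $M\subset V$ be the space of linear forms vanishing at $x$. We define
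\[
\psi:E\to T_x\PP^n\oplus\Sigma,\qquad (t,\sigma)\mapsto(v(t)(y),\sigma),
\]
and for any subspace $J\subset S$ we set
\[
\eps(J)=\dim\psi(f^{-1}(J)).
\]
Informally, $\eps(J)$ counts the conditions for a deformation of the equations in a direction of $J$ to be realized in the family without moving $x$. Let $S_x=f(\ker\psi)$, and let $\theta:S\to S/S_x$ be the quotient map. Since $f$ is surjective, $\psi(f^{-1}(J))/\psi(\ker f)$ is isomorphic to $J/(J\cap S_x)$. Hence
\begin{equation}\label{eqn:eps}
\eps(J)=\eps(0)+\dim\theta(J).
\end{equation}
Our estimates will be expressed in terms of the integer
\begin{equation}\label{eqn:m}
m=\mu+\delta+k(k+2)=(k+1)(n+1)-1-D+\mu.
\end{equation}

\section{Counting Sections}\label{sec:count}
\subsection{Sheaves in Positive Characteristic}\label{sec:frob}
The sheaves in the following lemma are those constructed in \cite[\S2]{imw}. We include a proof of the properties that we use.

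\begin{lemma}\label{lemma:ulrich}
Let $Y$ be a projective variety of dimension $k$ over an algebraically closed field of characteristic $p>0$, and let $\pi:Y\to\PP^k$ be finite. Set $L=\pi^*\CO(1)$ and $A=H^0(\PP^k,\CO(1))$. There are torsion-free coherent sheaves $\cU_q$ on $Y$, indexed by the powers $q$ of $p$, such that $u_q=h^0(\cU_q)$ tends to infinity and the following hold for each fixed $t\geq 0$:
\begin{enumerate}
\item\label{u1} $H^1(Y,\cU_q)=0$ for $q\gg0$;
\item\label{u2} $h^0(\cU_q\otimes L^t)=\binom{t+k}{k}u_q+o(u_q)$;
\item\label{u3} the kernel of $\Sym^tA\otimes H^0(\cU_q)\to H^0(\cU_q\otimes L^t)$ has dimension $o(u_q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P=(\PP^1)^k$, and let $\tau:P\to\PP^k$ be the quotient by the symmetric group. This map is finite and flat, with $\tau^*\CO(1)=\CO_P(1,\ldots,1)$. Writing $\Fr_q$ for the $q$th power absolute Frobenius of $Y$, we set
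\[
\cU_q=(\Fr_q)_*\,\pi^*\tau_*\CO_P(q,2q,\ldots,kq).
\]
This is the pushforward of a vector bundle under a finite surjective map, so it is torsion-free. Let $\cG=\tau^*\pi_*\CO_Y$, a sheaf of rank $e=\deg\pi$. By the projection formula, for every integer $t$ we have
\[
h^i(Y,\cU_q\otimes L^t)=h^i\big(P,\cG\otimes\CO_P(q(t+1),\ldots,q(t+k))\big).
\]

For $t\geq 0$ the bundle $\CO_P(t+1,\ldots,t+k)$ is ample. The higher cohomology thus vanishes for $q\gg0$, and
\[
h^0(\cU_q\otimes L^t)=e\,(t+1)\cdots(t+k)\,q^k+O(q^{k-1}).
\]
This gives claims \ref{u1} and \ref{u2}. For $-k\leq t\leq-1$, one of the numbers $t+1,\ldots,t+k$ is zero. By the syzygy theorem, $\cG$ has a finite resolution by direct sums of line bundles. The K\"unneth formula then shows that $h^i(\cU_q\otimes L^t)=O(q^{k-1})$ for all $i$.

For $t\geq 0$, the Koszul complex of $A$ bounds the dimension of the cokernel of $A\otimes H^0(\cU_q\otimes L^t)\to H^0(\cU_q\otimes L^{t+1})$ by
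\[
\sum_{i=1}^k\binom{k+1}{i+1}h^i(\cU_q\otimes L^{t-i})=O(q^{k-1}).
\]
By induction on $t$, the map in claim \ref{u3} has cokernel of dimension $o(u_q)$. Its source and target have the same dimension up to $o(u_q)$, so the same holds for its kernel.
\end{proof}

\subsection{Sections of the Tangent Bundle}\label{sec:sections}
We use these sheaves to prove an inequality in characteristic zero in which the degree of $Y$ does not appear.

\begin{prop}\label{prop:count}
Let $\varphi:Y\to\PP^n$ be a generically finite morphism from a complex projective variety of dimension $k$, and let $L=\varphi^*\CO(1)$. For some $j\geq 0$, consider a map of vector bundles
\[
\alpha:\cE=\varphi^*T_{\PP^n}\oplus L^{\oplus j}\longrightarrow\cN=\bigoplus_{i=1}^cL^{d_i}.
\]
Assume that:
\begin{enumerate}
\item the image of $H^0(\alpha)$ contains the pullback of a subspace of $S$ of codimension $w$;
\item the kernel of $H^0(\alpha)$ contains $z$ sections whose values at some point of $Y$ are linearly independent.
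\end{enumerate}
Then $z+D-w\leq(k+1)(n+j+1)-1$.
\end{prop}
\begin{proof}
Both $\cE$ and $\cN$ are pulled back from $\PP^n$. Their sections and the map $\alpha$ therefore descend to the Stein factorization of $\varphi$, and we may assume that $\varphi$ is finite. Choose a subspace $A\subset V$ of dimension $k+1$ with no base point on $\varphi(Y)$. It defines a finite morphism $\pi:Y\to\PP^k$.

The subspace $\bigoplus_i\Sym^{d_i}A$ of $S$ has dimension $D$. By the first assumption, it contains linearly independent elements $a_1,\ldots,a_h$ with $h\geq D-w$, such that $\varphi^*a_i=\alpha(s_i)$ for some $s_i\in H^0(\cE)$. Let $s_1',\ldots,s_z'$ be the sections from the second assumption.

All of these data are defined over a finitely generated subring of $\CC$. We pass to the geometric fiber over a general closed point of its spectrum. Then $Y$ is still a variety of dimension $k$, the map $\pi$ is finite, the $a_i$ are linearly independent, and the $s_i'$ are linearly independent at the generic point. We may thus work in positive characteristic and use the sheaves $\cU_q$ of Lemma \ref{lemma:ulrich}. Consider
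\[
\alpha_q:H^0(\cE\otimes\cU_q)\to H^0(\cN\otimes\cU_q).
\]

The image of $\alpha_q$ contains $\sum_ia_i\cdot H^0(\cU_q)$, which has dimension $hu_q-o(u_q)$. The sections $s_i'$ define a map $\cU_q^{\oplus z}\to\cE\otimes\cU_q$. It is generically injective, and hence injective since $\cU_q$ is torsion-free. It follows that the kernel of $\alpha_q$ has dimension at least $zu_q$. On the other hand, the Euler sequence gives an exact sequence
\[
0\to\cU_q\to(\cU_q\otimes L)^{\oplus(n+1+j)}\to\cE\otimes\cU_q\to0,
\]
so the source of $\alpha_q$ has dimension $((k+1)(n+j+1)-1)u_q+o(u_q)$. Dividing by $u_q$ and letting $q\to\infty$ completes the proof.
\end{proof}

\subsection{The First Bound}
We return to the notation of \S\ref{sec:tangent}.

\begin{prop}\label{prop:growth}
For every $(y,b)\in Y\times B$, every $j\geq 0$, and all $G_1,\ldots,G_j\in S'$,
\[
\eps(MG_1+\cdots+MG_j)\leq kj+m.
\]
\end{prop}
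\begin{proof}
Denote the left-hand side by $\eps$. We apply Proposition \ref{prop:count} to $\varphi_b$ and the map
\[
\alpha(\xi,l_1,\ldots,l_j)=dF(\xi)+\sum_il_iG_i.
\]
Consider the vector space
\[
H=\Big\{(t,l_1,\ldots,l_j)\in E\oplus V^{\oplus j}\ \Big|\ f(t)=\sum_il_iG_i\Big\},
\]
and let $\nu$ be the dimension of its projection to $\Sigma$. The subspace $f(E^\circ)+\sum_iVG_i$ has codimension $\mu-\nu$ in $S$. By \eqref{eqn:chain}, its pullback lies in the image of $H^0(\alpha)$. We may therefore take $w=\mu-\nu$.

Let $Z$ be the image of $H$ under
\[
(t,l_1,\ldots,l_j)\mapsto(\psi(t),l_1(x),\ldots,l_j(x))\in T_x\PP^n\oplus\Sigma\oplus L_y^{\oplus j}.
\]
Since $f$ is surjective, $Z$ maps onto $L_y^{\oplus j}$, with kernel $\psi(f^{-1}(\sum_iMG_i))$. Thus $\dim Z=j+\eps$. The vectors of $Z$ with vanishing $\Sigma$-component form a subspace of codimension $\nu$. They come from elements of $H$ with $t\in E^\circ$, and for these the section $(v(t),l_1,\ldots,l_j)$ is killed by $\alpha$, again by \eqref{eqn:chain}. We may therefore take $z=j+\eps-\nu$. The proposition gives
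\[
j+\eps+D-\mu\leq(k+1)(n+j+1)-1,
\]
which by \eqref{eqn:m} is the desired inequality.
\end{proof}

\begin{thm}\label{thm:first}
Every family of morphisms from $Y$ has codimension at least $-\delta-k(k+2)$. In particular, if $Y$ has a generically finite morphism to a $\kk$-generic complete intersection, then
\[
\mu_\kk(Y)\geq-\delta-k(k+2).
\]
\end{thm}
\begin{proof}
The case $j=0$ of Proposition \ref{prop:growth} shows that $m\geq 0$. The second claim follows from Lemma \ref{lemma:spread}.
\end{proof}

\begin{ex}[Degree $34$]\label{ex:2}
In the setting of Example \ref{ex:1}, a surface with a generically finite morphism to a $\kk$-generic hypersurface has at least $628-3n$ moduli. This excludes morphisms from $\PP^2$ for $n\leq 209$. The cases $n=210$ and $n=211$ require the results of the next section.
\end{ex}

\section{Non-Linear Images}\label{sec:main}
The goal of this section is to prove the following.

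\begin{thm}\label{thm:main}
The codimension $\mu$ of a non-linear family of morphisms from $Y$ satisfies
\[
\mu>-\delta+\frac{n}{6(k+1)}-(k^2+3k+1).
\]
In particular, the same inequality holds for $\mu_\kk(Y)$ whenever $Y$ has a generically finite morphism to a $\kk$-generic complete intersection whose image is not a $k$-plane.
\end{thm}

In terms of the integer $m\geq 0$ from \eqref{eqn:m}, we must show that
\begin{equation}\label{eqn:goal}
n<6(k+1)(m+k+1).
\end{equation}

\subsection{A Linear Space through the General Point}\label{sec:Lambda}
Let $K=\CC(Y\times B)$. In \S\ref{sec:Lambda} and \S\ref{sec:variation} we carry out the constructions of \S\ref{sec:tangent} at the generic point of $Y\times B$. Thus $W$, $V$, $S$, $S'$, $\Sigma$, $E$, and $M$ now denote vector spaces over $K$, the point $x$ lies in $\PP^n(K)$, and all linear subspaces are defined over $K$. Ranks over $K$ agree with ranks at a general closed point, so Proposition \ref{prop:growth} continues to hold. For a linear space $\Lambda$ through $x$, we abbreviate $\eps(\Lambda)=\eps(I_\Lambda)$.

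\begin{lemma}\label{lemma:Lambda}
There is a linear space $\Lambda$ through $x$, of some dimension $r\leq k$, such that:
\begin{enumerate}
\item\label{l1} $\eps(\Lambda)\leq(k+1)m+k+2k(k-r)$;
\item\label{l2} $\eps(\Lambda')\geq\eps(\Lambda)+2k(r-\dim\Lambda')$ for every linear space $\Lambda'$ with $x\in\Lambda'\subset\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose $G_1,G_2,\ldots\in S'$ inductively. Write $R_j=\theta(MG_1+\cdots+MG_j)$, with $R_0=0$. Each $G\in S'$ gives a map
\[
\beta_G:M\to(S/S_x)/R_{j-1},\qquad l\mapsto\theta(lG),
\]
and we take $G_j$ for which this map has the largest possible rank $r_j$. By Proposition \ref{prop:growth} and \eqref{eqn:eps},
\[
\eps(0)+r_1+\cdots+r_j\leq kj+m\qquad\text{for all }j\geq0.
\]
Hence some $r_j$ is at most $k$. For the first such index we have $j-1\leq m$, and so
\[
\eps(0)+\dim R_j\leq k(j-1)+m+k\leq(k+1)m+k.
\]

Let $M_0$ be the kernel of $\beta_{G_j}$. Every $\beta_G$ maps $M_0$ into the image of $\beta_{G_j}$, since otherwise $\beta_{G_j}+\lambda\beta_G$ would have rank greater than $r_j$ for general $\lambda\in K$. In other words, $\theta(M_0S')\subset R_j$. The forms in $M_0$ cut out a linear space $\Lambda_0$ through $x$ of dimension $r_j\leq k$, and $I_{\Lambda_0}=M_0S'$. Therefore $\eps(\Lambda_0)\leq(k+1)m+k$.

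Among the linear spaces $\Lambda$ with $x\in\Lambda\subset\Lambda_0$, choose one which minimizes $\eps(\Lambda)+2k\dim\Lambda$. Comparing it with $\Lambda_0$ gives claim \ref{l1}, and comparing it with $\Lambda'$ gives claim \ref{l2}.
\end{proof}

\subsection{Variation of the Linear Space}\label{sec:variation}
Fix $\Lambda$ as in Lemma \ref{lemma:Lambda}. Let $\widehat x\subset\hL\subset W$ be the subspaces corresponding to $x$ and $\Lambda$, and set $N=W/\hL$. We know that most deformations of the equations in the directions of $I_\Lambda$ do not move $x$. We will show that most of them do not move $\Lambda$ either.

An element $t\in E^\circ$ is a pair $(\partial,g)$, where $\partial$ is a derivation of $K$ over $\CC(Y)$ and $g$ is a matrix with entries in $K$. It acts on $W=K^{n+1}$ by $tw=\partial w+gw$. This identifies $E^\circ$ with a space of operators that is closed under commutators. The action extends to $V$ and to $S$ by the Leibniz rule, compatibly with commutators. Explicitly, for $G\in S$ and $w\in W$,
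\begin{equation}\label{eqn:leibniz}
\partial(G(w))=(tG)(w)+dG_w(tw).
\end{equation}
In these terms $f(t)=tF$, and $\ker\psi$ consists of those $t\in E^\circ$ with $t\widehat x\subset\widehat x$. In particular, $\ker\psi$ is closed under commutators.

For $t\in E^\circ$, the rule $w\mapsto tw\bmod\hL$ defines a $K$-linear map $a_0(t):\hL\to N$. This is the derivative of $\Lambda$ in the direction $t$. We set
\[
a:E\to\Hom(\hL,N)\oplus\Sigma,\qquad(t,\sigma)\mapsto(a_0(t),\sigma).
\]
The map $a$ is surjective, because $E^\circ$ contains $\mathfrak{gl}(W)$.

\begin{prop}\label{prop:variation}
We have $\dim a(f^{-1}(I_\Lambda))\leq2\eps(\Lambda)$.
\end{prop}
\begin{proof}
Let $E'=f^{-1}(I_\Lambda)\cap\ker\psi$, and set $\mathfrak a=a_0(E')$. The codimension of $E'$ in $f^{-1}(I_\Lambda)$ is $\eps(\Lambda)$, and $E'\subset E^\circ$. It thus suffices to show that $\dim\mathfrak a\leq\eps(\Lambda)$. Note that every element of $\mathfrak a$ vanishes on $\widehat x$.

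For $h\in\Hom(\hL,N)$ and $G\in I_\Lambda$, define a tuple of forms $h\cdot G$ on $\hL$ by
\[
(h\cdot G)(w)=dG_w(h(w)).
\]
This is well defined since $dG_w$ vanishes on $\hL$. We view $h\cdot G$ as an element of $S/I_\Lambda$. Set $Q=S/(S_x+I_\Lambda)$, and consider the linear map
\[
\Theta:I_\Lambda\to\Hom(\mathfrak a,Q),\qquad\Theta(G)(h)=h\cdot G.
\]
We will estimate its rank from both sides.

For the upper bound, observe that by \eqref{eqn:leibniz} we have $tG\equiv-a_0(t)\cdot G$ modulo $I_\Lambda$ for all $t\in E^\circ$ and $G\in I_\Lambda$. If $t_1,t_2\in E'$, then $[t_1,t_2]\in\ker\psi$, so
\[
t_1f(t_2)-t_2f(t_1)=f([t_1,t_2])\in S_x.
\]
It follows that
\[
a_0(t_1)\cdot f(t_2)=a_0(t_2)\cdot f(t_1)\qquad\text{in }Q.
\]
In particular, $\Theta(f(t_2))=0$ whenever $a_0(t_2)=0$, so $\Theta(f(E'))$ has dimension at most $\dim\mathfrak a$. By \eqref{eqn:eps}, the subspace $f(E')=I_\Lambda\cap S_x$ has codimension at most $\eps(\Lambda)$ in $I_\Lambda$. We obtain
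\begin{equation}\label{eqn:upper}
\rk\Theta\leq\eps(\Lambda)+\dim\mathfrak a.
\end{equation}

For the lower bound, choose a basis $h_1,\ldots,h_s$ of $\mathfrak a$. Set $N_0=0$ and
\[
N_i=h_1(\hL)+\cdots+h_i(\hL),\qquad n_i=\dim N_i/N_{i-1}.
\]
Let $N_i^\perp\subset N^*\subset V$ be the annihilator of $N_i$, and put $J_i=N_i^\perp S'$. This gives a filtration $I_\Lambda=J_0\supset J_1\supset\cdots\supset J_s$. Let $\Lambda_i\subset\Lambda$ be the linear space corresponding to $h_i^{-1}(N_{i-1})$. It contains $x$ and has codimension $n_i$ in $\Lambda$.

For $l\in N^*$ and $G\in S'$ we have $h\cdot(lG)=(l\circ h)\,G|_{\hL}$. As $l$ ranges over $N_{i-1}^\perp$, the form $l\circ h_i$ ranges over all linear forms on $\hL$ vanishing on $\Lambda_i$. Hence
\[
h_i\cdot J_i=0,\qquad h_i\cdot J_{i-1}=I_{\Lambda_i}/I_\Lambda.
\]
By \eqref{eqn:eps}, the image of the latter space in $Q$ has dimension $\eps(\Lambda_i)-\eps(\Lambda)$, which is at least $2kn_i$ by Lemma \ref{lemma:Lambda}. Evaluation at $h_i$ thus gives a map $\Theta(J_{i-1})/\Theta(J_i)\to Q$ of rank at least $2kn_i$. Summing over $i$, we find that $\rk\Theta\geq2k\dim N_s$.

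Finally, $\mathfrak a\subset\Hom(\hL/\widehat x,N_s)$, so $\dim\mathfrak a\leq k\dim N_s$. Therefore $\rk\Theta\geq2\dim\mathfrak a$. Together with \eqref{eqn:upper}, this gives $\dim\mathfrak a\leq\eps(\Lambda)$.
\end{proof}

\subsection{Symmetric Powers on a Curve}
The last ingredient is an estimate for degrees.

\begin{lemma}\label{lemma:degree}
Let $\cR$ be a globally generated bundle of rank $k+1$ and degree $e$ on a smooth projective curve, and let $\cS=\bigoplus_i\Sym^{d_i}\cR$. For every subsheaf $\cB\subset\cS$,
\[
\deg(\cS/\cB)\geq2e\left(\frac{D}{k+1}-\rk\cB\right).
\]
\end{lemma}
\begin{proof}
Since the base is a curve, $k$ general sections of $\cR$ are everywhere independent. They give an exact sequence $0\to\CO^{\oplus k}\to\cR\to\det\cR\to0$. Hence $\Sym^d\cR$ has a filtration whose quotients are line bundles, indexed by the monomials of degree $d$ in $k+1$ variables. The bundle attached to a monomial has degree $\ell e$, where $\ell$ is the exponent of the last variable.

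Among these monomials, the proportions with $\ell\geq1$ and with $\ell\geq2$ are
\[
\frac{d}{d+k}\qquad\text{and}\qquad\frac{d(d-1)}{(d+k)(d+k-1)}.
\]
Both increase with $d$, and for $d=2$ their sum is $2/(k+1)$. Thus the sum of $\min(\ell,2)$ over the $D$ graded pieces of $\cS$ is at least $2D/(k+1)$.

The induced filtration of $\cB$ has exactly $\rk\cB$ non-zero graded pieces. The corresponding pieces of $\cS/\cB$ are torsion sheaves, so they have non-negative degree. Each of the remaining pieces of $\cS/\cB$ has degree $\ell e\geq\min(\ell,2)e$. The omitted terms contribute at most $2\rk\cB$ to the sum above, and the claim follows.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:spread}, it is enough to prove \eqref{eqn:goal} for a non-linear family. Let $\Lambda$ and $r$ be as in Lemma \ref{lemma:Lambda}.

Suppose first that $r<k$. The map $a$ is surjective, and $f^{-1}(I_\Lambda)$ has codimension $D_r$ in $E$. By Proposition \ref{prop:variation} and Lemma \ref{lemma:Lambda},
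\begin{equation}\label{eqn:rank}
\delta_r+\mu\leq2\eps(\Lambda)\leq2(k+1)m+2k+4k^2.
\end{equation}
For $d\geq2$ we have
\[
\binom{d+r}{r}\Big/\binom{d+k}{k}=\prod_{i=1}^d\frac{r+i}{k+i}\leq\frac{(r+1)(r+2)}{(k+1)(k+2)}.
\]
Moreover $D\leq(k+1)(n+1)+\mu$, because $m\geq0$. It follows that
\[
D_r\leq\frac{(r+1)(r+2)}{k+2}(n+1)+\mu,
\]
and hence
\[
\delta_r+\mu\geq\frac{(r+1)(k-r)}{k+2}(n+1)-(r+1)^2\geq\frac{k(n+1)}{k+2}-k^2.
\]
Comparing with \eqref{eqn:rank} and using $k+1\leq 2k$, we get $n+1\leq(k+2)(4m+5k+2)$. Since $4(k+2)\leq6(k+1)$ and $(k+2)(5k+2)\leq6(k+1)^2$, this implies \eqref{eqn:goal}.

Suppose now that $r=k$. We regard $\Lambda$ as a rational map
\[
\Lambda:Y\times B\dashrightarrow\Gr(k+1,n+1),
\]
and return to working with closed points. Let $\Omega\subset Y\times B$ be a dense open set on which $\Lambda$ is defined, $\varphi_b(y)\in\Lambda(y,b)$, and the dimension of $a(f^{-1}(I_\Lambda))$ takes its generic value. By Proposition \ref{prop:variation} and Lemma \ref{lemma:Lambda}, that value is at most $2(k+1)m+2k$.

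If $\Lambda(y,b)$ were independent of $y$ on $\Omega$, then $\varphi_b(Y)$ would be a $k$-plane for general $b$, contrary to our assumption. So there are points $(y,b),(y',b)\in\Omega$ at which $\Lambda$ takes different values. Let $C$ be the normalization of an irreducible curve in $Y$ through $y$ and $y'$. The induced rational map on the smooth variety $C\times B$ is defined outside a subset of codimension at least two, and such a subset cannot dominate $B$. After replacing $b$ by a general point, we may therefore assume that $\Lambda$ is a morphism near $C\times\{b\}$, that it is non-constant on this curve, and that the image of the curve meets $\Omega$.

On $C$, let $\cR$ be the pullback of the dual of the tautological subbundle, and $\cQ$ the pullback of the tautological quotient bundle. Both are globally generated of the same degree $e>0$. Differentiating $g\cdot\Lambda(y,b)$ with respect to $(b,g)$ realizes $a$ as a surjection of vector bundles
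\[
a:E\otimes\CO_C\to\cT=(\cR\otimes\cQ)\oplus(\Sigma\otimes\CO_C).
\]
The bundle $\cT$ has rank $(k+1)(n-k)+\mu$ and degree $(n+1)e$.

Let $\cS=\bigoplus_i\Sym^{d_i}\cR$, and let $\cI$ be the kernel of the restriction map $S\otimes\CO_C\to\cS$. Composing with $f$ gives a surjection $E\otimes\CO_C\to\cS$, whose kernel $\cK$ is isomorphic to the direct sum of $\cI$ and a trivial bundle. Set $\cA=a(\cK)$ and $s=\rk\cA$, so that
\begin{equation}\label{eqn:s}
s\leq2(k+1)m+2k.
\end{equation}
The bundle $\cI$ is a quotient of $\cQ^*\otimes S'$. Both $\det\cQ$ and $\cQ^*\otimes\det\cQ\cong\bigwedge^{n-k-1}\cQ$ are globally generated, and hence so is $\cA\otimes\det\cQ$. Thus $\deg\cA\geq-se$, and
\[
\deg(\cT/\cA)\leq(n+1+s)e.
\]

On the other hand, $a$ induces a surjection $\cS\to\cT/\cA$. Its kernel has rank $s-\eta$, where $\eta=\delta+\mu$. Applying Lemma \ref{lemma:degree} and dividing by $e$, we obtain
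\[
\frac{2D}{k+1}-2(s-\eta)\leq n+1+s.
\]
Now $D\geq(k+1)(n-k)-\eta$, and $\eta\geq-k(k+2)>-(k+1)^2$ by Theorem \ref{thm:first}. Therefore
\[
n\leq3s+2k+1-\frac{2k}{k+1}\eta\leq3s+2k^2+4k+1.
\]
By \eqref{eqn:s}, we conclude that $n\leq6(k+1)m+2k^2+10k+1$, which again implies \eqref{eqn:goal}.
\end{proof}

\section{Applications}\label{sec:apps}
\subsection{Existence of Morphisms}
\begin{cor}\label{cor:exist}
Let $X\subset\PP^n$ be a $\kk$-generic complete intersection, and let $Y$ be a projective variety of dimension $k$. Assume that
\[
n\geq6(k+1)\big(k^2+3k+\mu_\kk(Y)\big).
\]
Then the following are equivalent:
\begin{enumerate}
\item\label{e1} there is a generically finite morphism $Y\to X$;
\item\label{e2} $X$ contains a $k$-plane;
\item\label{e3} $\delta\geq0$.
\end{enumerate}
\end{cor}
\begin{proof}
The tuples $F$ for which $X_F$ contains a $k$-plane form a closed subset of $S$ defined over $\QQ$. Since $n\geq4k$, Theorem \ref{thm:dm} shows that conditions \ref{e2} and \ref{e3} are equivalent. They imply condition \ref{e1} by Noether normalization. Conversely, suppose that condition \ref{e1} holds and $\delta\leq-1$. Then the image of $Y$ is not a $k$-plane, and Theorem \ref{thm:main} gives the contradiction $\mu_\kk(Y)>\mu_\kk(Y)$.
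\end{proof}

For most hypersurfaces, the hypothesis on $n$ can be removed.

\begin{cor}\label{cor:hyp}
Let $Y$ be a projective variety of dimension $k$, and assume that
\begin{equation}\label{eqn:hyp}
\binom{d+k}{k}\geq6k(k+1)^2(k+3).
\end{equation}
For every $n$, a very general hypersurface of degree $d$ in $\PP^n$ receives a generically finite morphism from $Y$ if and only if it contains a $k$-plane. Condition \eqref{eqn:hyp} holds for all but finitely many pairs $(d,k)$ with $d\geq5$.
\end{cor}
\begin{proof}
Choose $\kk$ with $\mu_\kk(Y)=0$. If there is such a morphism, Theorem \ref{thm:first} gives $(k+1)(n+1)>\binom{d+k}{k}$. Hence $n\geq6k(k+1)(k+3)$, and Corollary \ref{cor:exist} provides a $k$-plane. The converse is again Noether normalization.

For fixed $k$, the left-hand side of \eqref{eqn:hyp} increases to infinity with $d$. For $d=5$ it is a polynomial of degree five in $k$, while the right-hand side has degree four. This proves the last claim.
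\end{proof}

When $X$ has few $k$-planes, they are the only possible images. This is a higher-dimensional analogue of Pacienza's theorem on hypersurfaces of degree $2n-3$ \cite{pacienza}.

\begin{cor}\label{cor:only}
Let $X\subset\PP^n$ be a $\kk$-generic complete intersection, and let $Y$ be a projective variety of dimension $k$ with
\[
n\geq6(k+1)\big(\delta+\mu_\kk(Y)+k^2+3k+1\big).
\]
Then the image of every generically finite morphism $Y\to X$ is a $k$-plane.
\end{cor}
\begin{proof}
The hypothesis is the negation of the inequality in Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
Taking $\kk=\QQ$, these corollaries apply for large $n$ to whole classes of varieties at once. We have $\mu_\QQ(Y)=0$ for all varieties defined over number fields, and $\mu_\QQ(Y)\leq19$ for K3 surfaces. For abelian varieties, and for Fano manifolds by \cite{kmm}, $\mu_\QQ(Y)$ is bounded in terms of $k$.
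\end{rem}

\subsection{Rational Surfaces}
We now come to the situation studied in \cite{bs,br2}.

\begin{cor}\label{cor:surfaces}
Let $X\subset\PP^n$ be a $\QQ$-generic hypersurface of degree $d\geq 2$, and let $Y$ be a smooth projective rational surface of Picard number $\rho\geq2$.
\begin{enumerate}
\item If there is a generically finite morphism $Y\to X$, then
\[
\rho\geq\frac{(d+1)(d+2)}{4}-\frac{3n-2}{2}.
\]
\item If $n\geq36(\rho+3)$, then there is such a morphism if and only if
\[
(d+1)(d+2)\leq6(n-2).
\]
\end{enumerate}
\end{cor}
\begin{proof}
The surface $Y$ is obtained from a Hirzebruch surface by blowing up $\rho-2$ points in succession. Hirzebruch surfaces are defined over $\QQ$, and each point raises the transcendence degree by at most two. Thus $\mu_\QQ(Y)\leq2\rho-4$. We apply Theorem \ref{thm:first} and Corollary \ref{cor:exist} with $k=2$.
\end{proof}

A family of smooth genus zero curves over $\PP^1$ has a Hirzebruch surface as its total space. Hence if $n\geq180$ and $X$ contains no plane, every family of genus zero stable maps to $X$ over $\PP^1$ which sweeps out a surface has a member with reducible domain. This holds for maps of any degree. It fails as soon as $X$ contains a plane, as one sees from a pencil of lines.

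\begin{ex}[Degree $34$]\label{ex:3}
We finish Examples \ref{ex:1} and \ref{ex:2}. For $n=210$ and $n=211$ we have $\delta<0$ and $n\geq180$. By Corollary \ref{cor:exist}, no surface defined over $\overline\QQ$ has a generically finite morphism to a $\QQ$-generic hypersurface. Since a non-constant morphism from $\PP^2$ is finite, all morphisms from $\PP^2$ are constant. For $n=212$ we have $\delta=0$ and $n\geq198$. By Corollary \ref{cor:only}, the two-dimensional images of such surfaces are exactly the finitely many planes. For $n=34$, Corollary \ref{cor:surfaces} gives $\rho\geq315-50=265$.
\end{ex}

\subsection{Necessity of the Hypotheses}\label{sec:limits}
\begin{rem}
Corollary \ref{cor:exist} is false without a lower bound on $n$. A plane conic and a very general quartic surface both contain rational curves but no lines. For a fixed multidegree and a fixed $Y$, Theorem \ref{thm:first} confines morphisms with $\delta<0$ to the range $-k(k+2)\leq\delta\leq-1$, which consists of at most $k+1$ values of $n$. We do not decide these values when $n<6k(k+1)(k+3)$. In particular, they remain open for cubic and quartic hypersurfaces.
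\end{rem}

\begin{warning}
Our results do not extend to rational maps. If a very general cubic hypersurface in $\PP^n$ receives a non-constant morphism from $\PP^k$, then Theorem \ref{thm:first} gives $(k+2)(k+3)<6(n+1)$. By Theorem \ref{thm:dm}, the largest such $k$ is therefore $\sqrt{6n}+O(1)$. For $n\geq3$, however, the cubic is unirational, so it receives a dominant rational map from $\PP^{n-1}$. What Theorem \ref{thm:first} says about such a map is that any resolution of its indeterminacy has many moduli.
\end{warning}

We end with a family of examples in which the degrees stay small.

\begin{ex}[Intersections of quadrics]
Let $X\subset\PP^n$ be a very general intersection of $c$ quadrics, so that
\[
\delta=(k+1)\left(n-k-\frac{c(k+2)}{2}\right).
\]
For every $n$, a non-constant morphism $\PP^k\to X$ can exist only if $c(k+2)<2(n+1)$, by Theorem \ref{thm:first}. If $n\geq6k(k+1)(k+3)$, Corollary \ref{cor:exist} shows that one exists precisely when $c(k+2)\leq2(n-k)$.
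\end{ex}

\end{document}
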